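\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\title{Exotic symplectic quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\iso}{\cong}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\id}{\mathit{id}}
\newcommand{\scrB}{\mathcal{B}}
\newcommand{\scrE}{\mathcal{E}}
\newcommand{\scrK}{\mathcal{K}}
\newcommand{\scrM}{\mathcal{M}}
\newcommand{\scrN}{\mathcal{N}}
\newcommand{\scrO}{\mathcal{O}}
\newcommand{\scrT}{\mathcal{T}}
\newcommand{\scrV}{\mathcal{V}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle
\begin{abstract}
The quadric of complex dimension $10$ carries a symplectic form which has the same cohomology class and Chern classes as the Fubini-Study form, but is not deformation equivalent to it. The same holds for hypersurfaces of any fixed degree $d \geq 2$, in infinitely many dimensions. The new forms are obtained by exchanging a vanishing cycle for an exotic Lagrangian sphere.
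\end{abstract}

\section{Introduction}

Let $X \subset \bC P^{n+1}$ be a smooth hypersurface of degree $d \geq 2$, and $\omega_X$ the restriction of the Fubini-Study form. As a symplectic manifold, this depends only on $n$ and $d$. Call another symplectic form on $X$ {\em exotic} if none of its pullbacks by diffeomorphisms can be joined to $\omega_X$ by a path of symplectic forms. Write $\Theta_n$ for the group of homotopy $n$-spheres.

\begin{theorem} \label{th:main}
Suppose that $n \geq 6$ is even, and that $|\Theta_n|$ has a prime factor $p > d$. Then $X$ carries an exotic symplectic form. This form has the same cohomology class and Chern classes as $\omega_X$, and agrees with $\omega_X$ outside an arbitrarily small neighbourhood of a Lagrangian sphere.
\end{theorem}

An odd prime $p$ divides $|\Theta_n|$ for $n = 2p^2-2p-2$, so each degree is covered in infinitely many dimensions. The first case is the quadric $SO(12)/(SO(2) \times SO(10))$, where $n = 10$. Cubics and quartics appear for $n = 38$. All the forms we construct are monotone. On a quadric they cannot be K{\"a}hler, by the Kobayashi-Ochiai theorem \cite{ko}, whose symplectic analogue is therefore false.

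The uniqueness problem for symplectic forms is surveyed in \cite{salamon}. Inequivalent forms with the same Chern classes go back to Ruan \cite{ruan}, and there are monotone manifolds which fail to be K{\"a}hler for topological reasons \cite{fine-panov}. The monotone forms studied recently in \cite{smith-ward} are pullbacks of one K{\"a}hler form. To our knowledge, no exotic form was known on a homogeneous K{\"a}hler manifold with $b_2 = 1$. Our method does not apply to projective space itself, which contains no Lagrangian spheres in these dimensions.

Theorem \ref{th:main} comes from a flexibility statement and a rigidity statement, whose proofs are independent of each other. In both, $n \geq 6$ is even.

\begin{theorem} \label{th:flexible}
Let $\Sigma$ be a homotopy $n$-sphere of odd order in $\Theta_n$. There is a diffeomorphism of disc cotangent bundles $D^*\Sigma \rightarrow D^*S^n$, which restricts to a coorientation-preserving contactomorphism of their boundaries.
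\end{theorem}

\begin{theorem} \label{th:rigid}
Let $L \subset (X,\omega_X)$ be a Lagrangian homotopy sphere. Then the order of $L$ in $\Theta_n$ has no prime factor greater than $d$.
\end{theorem}

The starting point for Theorem \ref{th:flexible} is Seidel's description \cite{seidel14} of $T^*\Sigma$ as a Lefschetz fibration, whose monodromy is a product of two Dehn twists with different parametrizations. A Dehn twist can depend on its parametrization \cite{rizell-evans}. We show that two opposite changes cancel, up to a commutator supported in a ball (for related commutators, see \cite{cks}). We then remove the effect of that commutator using Murphy's $h$-principle \cite{murphy}. This takes up Sections \ref{sec:twists}--\ref{sec:lefschetz}.

Theorem \ref{th:rigid} is proved in Sections \ref{sec:discs} and \ref{sec:bordism}. It follows Abouzaid's idea \cite{abouzaid} of using a moduli space of holomorphic discs as a framed bordism. For cotangent bundles of spheres, restrictions of this kind are due to \cite{abouzaid, eks} in odd dimensions, and to \cite{alvarez, porcelli-smith} in general. Passing to a circle bundle over $L$, as we will do, is a standard device \cite{biran, eks}. The factor $(d-1)!$ which appears in the argument is familiar from Zhou's work on higher dilations \cite{zhou}.

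\section{Homotopy spheres\label{sec:spheres}}

Throughout, $n \geq 6$ is even, and $m = n-1$. We need the following classical facts.
\begin{itemize}
\item Gluing two discs gives isomorphisms $\pi_0(\Diff^c(\bR^m)) \iso \pi_0(\Diff^+(S^m)) \iso \Theta_n$, and this group is finite \cite{cerf, kervaire-milnor}.

\item Homotopy spheres are stably parallelizable. For even $n$, their framed bordism classes define an injective homomorphism $\Theta_n \rightarrow \pi_n^s/\mathrm{im}(J)$. Both its cokernel and $\mathrm{im}(J)$ have order at most $2$ \cite{kervaire-milnor}.

\item Let $p$ be an odd prime. The first $k > 0$ for which $\pi_k^s$ has $p$-torsion is $2p-3$. The first even such $k$ is $2p^2-2p-2$ \cite[Chapter XIII]{toda}.
\end{itemize}
We use the same letter for a diffeomorphism and for the induced symplectic automorphism of the cotangent bundle.

\begin{lemma} \label{th:path}
Suppose that $f \in \Diff^c(\bR^m)$ represents an element of odd order. There is a path $(k_t)_{0 \leq t \leq 1}$ of diffeomorphisms of $T^*\bR^m$, supported over a compact subset of $\bR^m$, such that $k_1 = f$, and $k_0$ is the identity on the unit disc bundle.
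\end{lemma}

\begin{proof}
Consider embeddings $\bR^m \times B^m \rightarrow \bR^{2m}$ which agree with the inclusion outside a compact subset. Their isotopy classes form a monoid $\scrK$ under juxtaposition. The underlying embeddings $\bR^m \rightarrow \bR^{2m}$ are unknotted \cite[Proposition 3.9]{budney}. Hence, changing the framing gives a surjective homomorphism $\pi_m(SO(m)) \rightarrow \scrK$. Its composition with the derivative $\scrK \rightarrow \pi_m(SO(2m))$ is the stabilization map. Because $m$ is odd, the kernel of stabilization is a finite $2$-group. The target $\pi_m(SO(2m)) = \pi_m(SO)$ has no odd torsion. Therefore, $\scrK$ is a group without odd torsion.

Restriction to the unit disc bundle defines a homomorphism $\pi_0(\Diff^c(\bR^m)) \rightarrow \scrK$, which must kill $f^{-1}$. By isotopy extension, there is a compactly supported isotopy $(h_t)$ of $T^*\bR^m$ with $h_1 = \id$, and such that $h_0 = f^{-1}$ on the unit disc bundle. Set $k_t = f h_t$.
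\end{proof}

\section{Reparametrized Dehn twists\label{sec:twists}}

Let $P = T^*S^m$, with its canonical one-form $\lambda$ and the round metric. We use the following model for the Dehn twist $\tau$. It moves $v \in P$ by the normalized geodesic flow for time $\vartheta(\|v\|)$. Here $\vartheta = \pi$ near zero, $\vartheta = 0$ on $[\frac12,\infty)$, and $\vartheta' < 0$ wherever $0 < \vartheta < \pi$. Near the zero-section, $\tau$ is induced by the antipodal map. If $F_x = T^*_xS^m$ is a fibre, then the part of $\tau^{\pm 1}(F_x)$ lying over $S^m \setminus \{\pm x\}$ is the graph of a closed one-form.

\begin{definition}
A {\em marked automorphism} of $P$ is a path $\phi = (\phi_t)_{0 \leq t \leq 1}$ of compactly supported diffeomorphisms, such that $\phi_0 = \id$ and $\phi_1$ is symplectic. Write $G$ for the group of deformation classes of marked automorphisms, under pointwise composition.
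\end{definition}

The markings serve to keep track of diffeomorphism types. Any conformally symplectic automorphism of $P$ acts on $G$ by conjugation, and that action is invariant under isotopies of such automorphisms. In particular, fibrewise rescalings and the group $SO(m+1)$ act trivially.

\begin{lemma} \label{th:central}
Conjugation by $\tau$ acts trivially on $G$.
\end{lemma}

\begin{proof}
By rescaling, any class can be represented by a path supported close to the zero-section. There, $\tau$ is induced by the antipodal map, which lies in $SO(m+1)$ since $m$ is odd.
\end{proof}

Fix points $x,y \in S^m$ with $y \neq \pm x$. Take small disjoint coordinate discs $D_x$ and $D_y$ around them, where $D_x$ avoids $\pm y$. Let $f \in \Diff^+(S^m)$ be supported in $D_x$, and represent an element of odd order in $\Theta_n$. Lemma \ref{th:path} gives diffeomorphisms $k_t$ of $P$ supported in $T^*D_x$, with $k_1 = f$. After rescaling, we may assume that $k_0$ is the identity on the unit disc bundle of the round metric, so that it commutes with $\tau$. Hence
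\begin{equation} \label{eq:delta}
\delta_t = k_t \tau k_t^{-1} \tau^{-1}
\end{equation}
is a marked automorphism $\delta$. Its endpoint is the discrepancy between the reparametrized Dehn twist $f\tau f^{-1}$ and $\tau$.

\begin{lemma} \label{th:fibre}
Given any cotangent fibre $F \subset P$, the class $\delta \in G$ has a representative whose endpoint maps $F$ to itself.
\end{lemma}

\begin{proof}
Since rotations act trivially, we may take $F = F_y$. Over $D_x$, the Lagrangian $\tau^{-1}(F)$ is the graph of some $du$. Applying $f^{-1}$ replaces that piece by the graph of $d(u \circ f)$, and changes nothing else. The function $u \circ f - u$ has compact support in $D_x$. By linear interpolation, $f^{-1}\tau^{-1}(F)$ is therefore related to $\tau^{-1}(F)$ by a compactly supported Hamiltonian isotopy. Apply $f\tau$ to both. This gives a compactly supported Hamiltonian isotopy from $\delta_1(F)$ to $f(F) = F$. Composing $\delta$ with it does not change the class in $G$.
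\end{proof}

\begin{lemma} \label{th:commutator}
There is a marked automorphism $\beta$, supported in a Darboux ball, such that
\begin{equation} \label{eq:commutator}
f^{-1} \delta f = \delta \beta \quad \text{in $G$.}
\end{equation}
\end{lemma}

\begin{proof}
Choose $g \in \Diff^+(S^m)$ isotopic to $f^{-1}$ and supported in $D_y$. The left hand side of \eqref{eq:commutator} equals $g \delta g^{-1}$. Write $\delta_t = k_t B_t$, where $B_t = \tau k_t^{-1} \tau^{-1}$. Since $g$ commutes with $k_t$,
\begin{equation}
\beta_t := \delta_t^{-1} g \delta_t g^{-1} = B_t^{-1} \, (g B_t g^{-1}).
\end{equation}
The map $g$ is supported in $T^*D_y$, and $B_t$ in $\tau(T^*D_x)$. Let $I$ be the intersection of those two sets. Because $D_x \cap D_y = \emptyset$, it lies in the unit disc bundle. Outside
\begin{equation} \label{eq:support}
I \cup g(I) \cup B_t^{-1}(I),
\end{equation}
the maps $g B_t g^{-1}$ and $B_t$ agree. Indeed, if a point $v$ outside \eqref{eq:support} lies in $\tau(T^*D_x)$, then $g$ fixes both $v$ and $B_t(v)$. If it does not, then $B_t$ fixes both $v$ and $g^{-1}(v)$.

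Now shrink $D_x$ and $D_y$, conjugating $k_t$ and $g$ by the maps $(q,v) \mapsto (\epsilon q, v)$ in the respective cotangent coordinates. This does not affect the classes in $G$. There is a constant $R > 1$, independent of $\epsilon$ and $t$, such that $k_t$ and $g$ map the unit disc bundle into $\{\|v\| \leq R\}$. Since $\tau$ preserves $\|v\|$, it follows that for small $\epsilon$, \eqref{eq:support} lies in any prescribed neighbourhood of
\begin{equation}
\big(F_y \cup \tau(F_x)\big) \cap \{\|v\| \leq R\}.
\end{equation}
This is a union of two Lagrangian discs, which meet transversally in a single interior point. By the Lagrangian neighbourhood theorem, it has a neighbourhood symplectomorphic to a star-shaped neighbourhood of $(B^m \times 0) \cup (0 \times B^m) \subset \bR^{2m}$. Conjugation by dilations of $\bR^{2m}$ then deforms $\beta$ until it is supported in a small ball.
\end{proof}

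The class $\beta$ is central in $G$, because a small ball can be moved out of any compact set by a Hamiltonian isotopy.

\section{Contact structures\label{sec:contact}}

Contact structures will be cooriented, and considered up to compactly supported isotopy on a fixed manifold. Take $J^1S^m = P \times \bR$, with the contact form $dz + \lambda$. Given a marked automorphism $\phi$, write $\phi_1^*\lambda = \lambda - dh$, where $h$ has compact support. Then $\hat\phi(v,z) = (\phi_1(v), z+h(v))$ preserves the contact form. Choose $\chi: \bR \rightarrow [0,1]$, equal to $0$ for $z \ll 0$ and to $1$ for $z \gg 0$, such that $|\chi'| \cdot \max |h| < 1$. Let $\Phi$ be the composition of the diffeomorphisms
\begin{equation} \label{eq:big-phi}
(v,z) \longmapsto (v,z+\chi(z)h(v)) \quad \text{and} \quad (v,z) \longmapsto (\phi_{\chi(z)}(v),z),
\end{equation}
in that order. It is the identity for $z \ll 0$ or $\|v\| \gg 0$, and equals $\hat\phi$ for $z \gg 0$. Hence, the contact structure $\xi_\phi = \ker \Phi^*(dz+\lambda)$ is standard outside a compact subset. In effect, we have cut along $P \times \{0\}$ and reglued by $\hat\phi$, using the marking to identify the outcome with the original manifold.

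Let $(Y,\xi)$ be a connected contact manifold of dimension $2m+1$, and $K: S^m \rightarrow Y$ a Legendrian embedding. By rescaling $(v,z)$, one can fit the nonstandard part of $\xi_\phi$ into a standard neighbourhood of $K$. Denote the resulting contact structure on $Y$ by $\xi(K,\phi)$.

There is a simpler local operation of the same kind. Let $\scrM$ be the set of isotopy classes of contact structures on $\bR^{2m+1}$ which agree with the standard one $\xi_0$ outside a compact subset. Any $b \in \scrM$ can be inserted into a Darboux ball in $Y$. The outcome $\xi \# b$ is independent of the ball, since Darboux balls can be shrunk and moved around. This makes $\scrM$ into a commutative monoid, with unit $\xi_0$. The construction has the following properties.
\begin{itemize}
\item $\xi(K,\phi)$ depends only on $\phi \in G$ and on the Legendrian isotopy class of the parametrized sphere $K$. For $g \in \Diff(S^m)$,
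\begin{equation} \label{eq:reparam}
\xi(K \circ g,\phi) = \xi(K, g \phi g^{-1}).
\end{equation}

\item Let $K'$ be a small pushoff of $K$ in the Reeb direction. Then
\begin{equation} \label{eq:stack}
\xi(K,\phi\psi) = \big(\xi(K,\phi)\big)(K',\psi).
\end{equation}
To see that, compose the two diffeomorphisms \eqref{eq:big-phi}, with the cutoff for $\psi$ placed far above that for $\phi$.

\item Take $\beta$ from Lemma \ref{th:commutator}. The modification which it defines takes place in the product of a ball and an interval, hence in a Darboux ball. There are therefore mutually inverse elements $b^{\pm 1} \in \scrM$, independent of $(Y,\xi,K)$, such that
\begin{equation} \label{eq:local}
\xi(K,\beta^{\pm 1}) = \xi \# b^{\pm 1}.
\end{equation}
\end{itemize}

\begin{lemma} \label{th:invertible}
For any Legendrian embedding $K: S^m \rightarrow \bR^{2m+1}$, the element $\zeta = \xi_0(K,\delta) \in \scrM$ is invertible.
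\end{lemma}

\begin{proof}
We may assume that the Lagrangian projection of $K$ has only transverse double points, and that the corresponding Reeb chords have distinct lengths $t_1,\dots,t_l$. Let $K_t$ be the image of $K$ translated by $t > 0$ in $z$-direction. If $t \neq t_i$, this is disjoint from $K$. It is then a Legendrian submanifold for $\zeta$, provided that the modification is made sufficiently close to $K$. The isotopy class of the pair $(\zeta,K_t)$ is independent of choices, and locally constant in $t$.

We claim that this class does not change when $t$ crosses $t_i$. At that moment, $K_t$ meets $K$ in a single point. Extend the Lagrangian projection of $K$ to a symplectic immersion of a neighbourhood of the zero-section in $P$, in such a way that the other branch through the relevant double point becomes a fibre $F$. Lifting this gives a standard neighbourhood of $K$ in which, for $t$ close to $t_i$, the submanifold $K_t$ appears as $F \times \{t-t_i\}$.

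Choose a representative of $\delta$ as in Lemma \ref{th:fibre}. The associated function $h$ vanishes on $F$, because $\lambda$ does. Hence $\hat\delta$ preserves each $F \times \{s\}$. The submanifolds
\begin{equation}
\Phi^{-1}(F \times \{s\}) \subset J^1S^m, \quad s \in \bR,
\end{equation}
are Legendrian for $\xi_\delta$. They agree with $F \times \{s\}$ in the region $\|v\| \gg 0$, and are equal to it if $|s| \gg 0$. After rescaling, they provide a Legendrian isotopy for $\zeta$ from $K_{t_i-\epsilon}$ to $K_{t_i+\epsilon}$, which proves the claim. This isotopy need not respect parametrizations.

It follows that the pushoff $K'$ is Legendrian isotopic, with respect to $\zeta$, to some parametrization $K''$ of $K_t$ with $t \gg 0$. The latter is separated from the nonstandard part of $\zeta$ by a horizontal hyperplane. By \eqref{eq:stack},
\[
\xi_0 = \zeta(K',\delta^{-1}) = \zeta(K'',\delta^{-1}) = \zeta \,\#\, \xi_0(K'',\delta^{-1}). \qedhere
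\]
\end{proof}

We will use two results of Murphy. First, for odd $m \geq 3$, Legendrian embeddings $S^m \rightarrow \bR^{2m+1}$ with the same rotation class and Thurston-Bennequin number are formally isotopic \cite[Appendix A]{murphy}. Secondly, formally isotopic loose Legendrian embeddings are Legendrian isotopic \cite[Theorem 1.2]{murphy}. Both statements concern parametrized embeddings.

\begin{lemma} \label{th:trivial}
The element $b \in \scrM$ from \eqref{eq:local} is trivial.
\end{lemma}

\begin{proof}
Take a loose Legendrian embedding $K: S^m \rightarrow \bR^{2m+1}$. Composition with $f^{-1}$ does not affect its Thurston-Bennequin number. It changes the rotation class by the image of $[f^{-1}]$ under the derivative homomorphism
\begin{equation}
\pi_0(\Diff^c(\bR^m)) \longrightarrow \pi_m(\mathit{GL}(m,\bC)) \iso \bZ,
\end{equation}
which vanishes because its domain is finite. Hence, $K \circ f^{-1}$ is Legendrian isotopic to $K$. Set $\zeta = \xi_0(K,\delta)$. By \eqref{eq:commutator} and \eqref{eq:reparam}--\eqref{eq:local},
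\begin{equation}
\zeta = \xi_0(K \circ f^{-1},\delta) = \xi_0(K,f^{-1}\delta f) = \xi_0(K,\delta\beta) = \zeta \# b.
\end{equation}
Lemma \ref{th:invertible} allows us to cancel $\zeta$.
\end{proof}

\section{Lefschetz fibrations\label{sec:lefschetz}}

Let $j_0,j_1$ be two embeddings of the unit disc bundle of $P$ into $P$. We form a Lefschetz fibration over the disc, whose fibre is a large disc bundle in $P$, by inserting two copies of the standard local model along $j_0$ and $j_1$ (see \cite[Section 16]{seidel08}). Write $E(j_0,j_1)$ for its total space, with corners rounded. The boundary is the open book with monodromy
\begin{equation} \label{eq:monodromy}
(j_0 \tau j_0^{-1})(j_1 \tau j_1^{-1}).
\end{equation}
This construction makes sense for smooth embeddings, and works in smooth families. If $j_0,j_1$ are symplectic, the total space is a Liouville domain, and the contact structure on its boundary is that associated to the open book \cite{vankoert}.

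Suppose that $j_0,j_1$ are induced by $f_0,f_1 \in \Diff^+(S^m)$. By \cite[Lemmas 7.1, 8.1, 8.2]{seidel14}, $E(f_0,f_1)$ is then Liouville deformation equivalent to the disc cotangent bundle of the homotopy sphere $\pm([f_1] - [f_0]) \in \Theta_n$.

\begin{proof}[Proof of Theorem \ref{th:flexible}]
Since $\Sigma$ has odd order, we can choose $f$ as in Section \ref{sec:twists} with $2[f] = [\Sigma]$. Consider the smooth family
\begin{equation}
E_t = E(k_t,\, f^{-1}k_{1-t}), \quad 0 \leq t \leq 1.
\end{equation}
Its endpoints are $E_0 = E(\id,\id)$ and $E_1 = E(f,f^{-1})$, which we identify with $D^*S^n$ and $D^*\Sigma$, respectively. Write the monodromy \eqref{eq:monodromy} of $E_t$ as $\mu_t \tau^2$. Then $\mu = (\mu_t)$ is a marked automorphism.

This isotopy of monodromies trivializes the family of boundaries $\partial E_t$. Extend the trivialization to the family $E_t$, so as to get a diffeomorphism $E_1 \rightarrow E_0$. The contact open book $\partial E_1$ is obtained from $(\partial E_0,\xi)$ by cutting along a page and regluing by $\hat\mu$. The identification just chosen is that from \eqref{eq:big-phi}. Hence, the contact structure of $\partial E_1$ becomes $\xi(K,\mu^{\pm 1})$, where $K$ is the zero-section in a page. The sign depends on conventions and will not matter.

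By \eqref{eq:delta}, $k_t \tau k_t^{-1} = \delta_t \tau$, and $\tau f = \delta_1^{-1} f \tau$. Therefore
\begin{equation}
\mu_t = (\delta_t \tau)\,(f^{-1} \delta_{1-t} \tau f)\, \tau^{-2}
= \delta_t \; \tau\, \big(f^{-1} \delta_{1-t}\delta_1^{-1} f\big)\, \tau^{-1}.
\end{equation}
The path $(\delta_{1-t}\delta_1^{-1})$ is homotopic to $(\delta_t^{-1})$ rel endpoints. Using Lemmas \ref{th:central} and \ref{th:commutator}, we find that in $G$,
\begin{equation}
\mu = \delta \,(f^{-1}\delta^{-1} f) = \delta \beta^{-1} \delta^{-1} = \beta^{-1}.
\end{equation}
By \eqref{eq:local} and Lemma \ref{th:trivial}, $\xi(K,\mu^{\pm 1})$ is isotopic to $\xi$. Gray's theorem then allows us to modify the diffeomorphism $E_1 \rightarrow E_0$ in a collar, so that it becomes a contactomorphism on the boundary.
\end{proof}

\begin{remark}
As a consequence, the contact boundary of $D^*\Sigma$ admits a periodic Reeb flow, conjugate to the geodesic flow of the round sphere. The associated fibred twist is a compactly supported analogue of the squared Dehn twist on $T^*\Sigma$, of the kind discussed in \cite[Remark 9.2]{seidel14}.
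\end{remark}

\section{Holomorphic discs\label{sec:discs}}

We turn to Theorem \ref{th:rigid}. Let $L \subset X$ be a Lagrangian homotopy sphere, and $p > d$ a prime dividing $|\Theta_n|$. Set $N = n+2$ and $r = d-1$. By Section \ref{sec:spheres}, $n \geq 2p^2-2p-2 > 2r$. We may assume that $X$ is defined by the Fermat polynomial $Q(w) = w_1^d + \cdots + w_N^d$. This vanishes on a linear subspace of dimension $N/2$, hence on one of dimension $r+1$, which we denote by $\Pi \subset \bC^N$. Since $2r < n$, a small Hamiltonian isotopy makes $L$ disjoint from the projectivization $\bC P^r$ of $\Pi$.

The Hopf bundle is flat over $L$, so there is a horizontal lift $\iota: L \rightarrow S^{2N-1}$. The entire preimage
\begin{equation}
\hat{L} = \{e^{i\alpha}\iota(x)\} \iso S^1 \times L
\end{equation}
is Lagrangian in the cone $Q^{-1}(0) \setminus \{0\}$, and disjoint from $\Pi$. The symplectic area of a disc in $\bC^N$ with boundary on $\hat{L}$ is $\pi$ times the winding number of $\alpha$.

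Because $Q$ is a submersion along $\hat{L}$, we can extend $\iota$ to $L \times (-s_0,s_0)$ in such a way that $Q(\iota(x,s)) = s$. For small $s_0$, the points $e^{i\alpha}\iota(x,s)$ form a totally real $N$-dimensional submanifold $\Gamma \subset \bC^N$. Let $\scrB$ be the Hilbert manifold of loops of Sobolev class $H^2$,
\begin{equation} \label{eq:loops}
(\alpha,x,s): S^1 \longrightarrow \bR \times L \times (-s_0,s_0), \qquad \textstyle \int \alpha = \int s = 0.
\end{equation}
We think of these as loops $\gamma = e^{i\alpha}\iota(x,s)$ in $\Gamma$. Write $\gamma = \gamma_- + \gamma_+$, where $\gamma_-$ consists of the Fourier modes $z^k$ with $k < 0$, and $\gamma_+$ extends holomorphically to the unit disc. Let $H_- \subset H^2(S^1,\bC^N)$ be the subspace of negative modes.

Take $y$ in the unit sphere $S(\Pi)$. Since $Q(y) = 0$, we can expand $Q(ty+w) = \sum_{j=0}^r t^j Q_j(y,w)$. For $\epsilon \geq 0$ and $1 \leq k \leq r$, define
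\begin{equation}
e_k(\epsilon,y,\gamma) = \sum_{j=k}^r \epsilon^{j-k} \big(\text{coefficient of $z^{j-k}$ in $Q_j(y,\gamma_+(z))$}\big).
\end{equation}
We will study the following equations for $(\epsilon,y,\gamma) \in [0,\infty) \times S(\Pi) \times \scrB$:
\begin{align}
& \gamma_- - \epsilon y z^{-1} = 0, \label{eq:first} \\
& e_1 = \cdots = e_r = 0. \label{eq:second}
\end{align}
If \eqref{eq:first} holds, the polar part of $Q(\gamma)$ is $\sum_k \epsilon^k e_k z^{-k}$. The circle acts freely by
\begin{equation} \label{eq:action}
\rho \cdot (\epsilon,y,\gamma) = (\epsilon,\rho y, \gamma(\rho^{-1}\,\cdot)).
\end{equation}
The left hand side of \eqref{eq:first} is equivariant for the rotation action on $H_-$, and $e_k$ has weight $k$.

\begin{remark}
Solutions with $\epsilon > 0$ project to holomorphic discs in $X$, with boundary on $L$ and centre on $\bC P^r$. As $\epsilon \rightarrow 0$, they degenerate to lines joining $L$ to $\bC P^r$. Dividing the polar coefficients by $\epsilon^k$ turns that degeneration into an ordinary boundary of a Fredholm problem. For that reason, no gluing theorem will be needed.
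\end{remark}

\begin{lemma} \label{th:compact}
(i) For $\epsilon = 0$, the solutions of \eqref{eq:first} are the constant loops in $\iota(L)$. At those loops, the derivative of $\scrB \rightarrow H_-$, $\gamma \mapsto \gamma_-$, is onto.

(ii) The set of solutions of \eqref{eq:first} and \eqref{eq:second} is compact.
\end{lemma}

\begin{proof}
In both situations, $Q(\gamma) = e^{id\alpha}s$ extends holomorphically to the disc. Let $a$ be a holomorphic function whose imaginary part on the boundary is $d \cdot \alpha$. Then $e^{-a}Q(\gamma)$ has real boundary values $e^{-\mathrm{re}(a)}s$, hence is constant. Since $\int s = 0$, that constant vanishes. So $\gamma$ lies in $\hat{L}$, and has winding number zero.

If $\epsilon = 0$, then $\gamma$ bounds a holomorphic disc of zero area. It is therefore constant, and \eqref{eq:loops} forces $\alpha = 0$. Tangent vectors at such a loop are loops in a fixed real form of $\bC^N$. Their negative Fourier coefficients can be prescribed arbitrarily, and \eqref{eq:loops} only constrains the constant term. This proves (i).

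For (ii), consider $u(z) = z\gamma(z)$. This is a holomorphic disc in $\bC^N$ with boundary on $\hat{L}$, of area $\pi$, satisfying $u(0) = \epsilon y \in \Pi$. By the maximum principle, $\epsilon \leq 1$. The isotropic submanifold $\hat{L}$ has trivial symplectic normal bundle, so it is contained in a closed Lagrangian submanifold $\hat{L} \times S^1$ of $\bC^N$. The usual regularity and compactness theorems \cite[Chapter 4]{mcduff-salamon} therefore apply.

Suppose that a sequence of such discs has no smoothly convergent subsequence. Then a disc bubbles off at the boundary. It has boundary on $\hat{L}$, hence takes up the entire area $\pi$. Away from the bubble point, a subsequence must then converge to a constant in $\hat{L}$. But the points $u(0)$ lie in $\Pi$, which is disjoint from $\hat{L}$, a contradiction. Finally, smooth convergence of $u$ implies that of $(\alpha,x,s)$, in view of \eqref{eq:loops}.
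\end{proof}

Let $Z \subset \scrB$ be the set of loops occurring in either part of Lemma \ref{th:compact}. It is compact and invariant under rotation. Write $V_l \subset H_-$ for the span of the modes $z^{-1},\dots,z^{-l}$, with coefficients in $\bC^N$.

\begin{lemma} \label{th:thickening}
For large $l$, there is an invariant open neighbourhood $\scrT$ of $Z$ in $\{\gamma \in \scrB : \gamma_- \in V_l\}$, which is a finite-dimensional manifold with a smooth circle action. Its tangent bundle admits an equivariant isomorphism
\begin{equation} \label{eq:tangent}
T\scrT \oplus \bR^2 \iso \bR^N \oplus V_l,
\end{equation}
where the action on $\bR^2$ and $\bR^N$ is trivial.
\end{lemma}

\begin{proof}
Since $L$ is stably parallelizable, we can choose a frame of $T\Gamma$ along the image of $\iota$. This is a map $A: L \times (-s_0,s_0) \rightarrow \mathit{GL}(N,\bC)$, such that the tangent space to $\Gamma$ at $e^{i\alpha}\iota(x,s)$ is $e^{i\alpha}A(x,s)\bR^N$. Because $n$ is even, $\pi_n(\mathit{GL}(N,\bC)) = 0$. There is therefore a homotopy $(A_t)$ from the constant identity matrix $A_0$ to $A_1 = A$. For $\gamma \in \scrB$ and $t \in [0,1]$, consider
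\begin{equation}
D_{\gamma,t}: H^2(S^1,\bR^N) \longrightarrow H_-, \qquad
D_{\gamma,t}(\eta) = \big(e^{it\alpha} A_t(x,s)\, \eta \big)_-.
\end{equation}
These are linear Riemann-Hilbert operators, hence Fredholm. They depend continuously and equivariantly on $(\gamma,t)$. The derivative of $\gamma \mapsto \gamma_-$ is the restriction of $D_{\gamma,1}$ to $T_\gamma\scrB$, which is the codimension $2$ subspace cut out by the two invariant conditions in \eqref{eq:loops}.

The union of the $V_l$ is dense in $H_-$. For large $l$ and all $\gamma \in Z$, it follows that each $D_{\gamma,t}$, as well as $D_{\gamma,1}|T_\gamma\scrB$, maps onto $H_-/V_l$. Define $\scrT$ as the set of all $\gamma$ with $\gamma_- \in V_l$ for which these surjectivity conditions hold. By the implicit function theorem, it is a finite-dimensional manifold. The circle acts continuously and by diffeomorphisms, hence smoothly \cite{montgomery}.

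The spaces $D_{\gamma,t}^{-1}(V_l)$ form an equivariant vector bundle over $\scrT \times [0,1]$. At $t = 1$, it contains $T\scrT$ with trivial quotient $\bR^2$. At $t = 0$, it consists of the real trigonometric polynomials of degree $\leq l$, hence is $\bR^N \oplus V_l$. This gives \eqref{eq:tangent}.
\end{proof}

\section{Framed bordism\label{sec:bordism}}

Using \eqref{eq:action}, form the manifold with boundary
\begin{equation}
\scrE = [0,\infty) \times \big(S(\Pi) \times \scrT\big)/S^1,
\end{equation}
which fibres over $\bC P^r$. Let $\scrV \rightarrow \bC P^r$ be the vector bundle associated to the representation $V_l$, and set $\scrN = \scrO(1) \oplus \cdots \oplus \scrO(r)$. The left hand sides of \eqref{eq:first} and \eqref{eq:second} define a smooth section $(\sigma_1,\sigma_2)$ of the pullback of $\scrV \oplus \scrN$ to $\scrE$. By Lemma \ref{th:compact}, its zero set is compact. Moreover, $\sigma_1|\partial\scrE$ vanishes transversally, and precisely along $\bC P^r \times L$.

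A generic holomorphic section of $\scrN \rightarrow \bC P^r$ has $r!$ transverse zeros, all of which are positive. Change $\sigma_2$ on a compact subset, so that along $\bC P^r \times L$ it is the pullback of such a section. Then perturb $(\sigma_1,\sigma_2)$ on a compact subset of the interior, so that it becomes transverse to zero. The resulting zero set $W$ is a compact manifold, and
\begin{equation} \label{eq:boundary}
\partial W = \{\text{$r!$ points in $\bC P^r$}\} \times L.
\end{equation}
By \eqref{eq:tangent}, $T\scrE$ is stably isomorphic to the pullback of $\bR^{n+1} \oplus T\bC P^r \oplus \scrV$. Hence $W$ has dimension $n+1$, and its tangent bundle is stably isomorphic to the pullback of the virtual bundle
\begin{equation}
\nu = T\bC P^r - \scrN,
\end{equation}
which has rank zero. Each component of \eqref{eq:boundary} maps to a point of $\bC P^r$, and so inherits a stable framing. These framings all induce the same orientation of $L$. This holds because the components are cut out of the connected manifold $\bC P^r \times L$ by zeros of the same sign.

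\begin{proof}[Proof of Theorem \ref{th:rigid}]
Consider closed $n$-manifolds with a map to $\bC P^r$, and a stable isomorphism between their tangent bundle and the pullback of $\nu$. Their bordism group is $\pi_n$ of the Thom spectrum $\mathit{Th}(-\nu)$. The inclusion of the bottom cell induces a map
\begin{equation} \label{eq:bottom}
\pi_n^s \longrightarrow \pi_n(\mathit{Th}(-\nu)),
\end{equation}
which takes a framed manifold and maps it to a point. The existence of $W$ shows that the sum of the $r!$ framed copies of $L$ in \eqref{eq:boundary} lies in the kernel of \eqref{eq:bottom}.

The Thom spectrum has one cell in each of the dimensions $0,2,\dots,2r$. Its attaching maps involve only stable stems of positive odd degree at most $2r-1$. Since $2r-1 < 2p-3$, those stems vanish after localization at $p$. So $\mathit{Th}(-\nu)$ is $p$-locally a wedge of spheres, and \eqref{eq:bottom} is $p$-locally injective.

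Modulo $\mathrm{im}(J)$, the class of a homotopy sphere depends only on its orientation and not on its framing. Hence, $r!\,[L]$ vanishes in the localization of $\pi_n^s/\mathrm{im}(J)$ at $p$. The factor $r!$ is prime to $p$, and $\Theta_n$ injects into $\pi_n^s/\mathrm{im}(J)$. Therefore, the order of $L$ is prime to $p$.
\end{proof}

\section{Construction of the exotic forms}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $d \geq 2$, the hypersurface $X$ contains a Lagrangian standard sphere, namely the vanishing cycle of a nodal degeneration. Let $U \subset X$ be a small Weinstein neighbourhood of it. Choose $\Sigma \in \Theta_n$ of order $p$, noting that $p$ is odd.

By Theorem \ref{th:flexible}, we can transport the Liouville form of $D^*\Sigma$ to $U$, so that it induces the given cooriented contact structure on $\partial U$. Multiply that form by a small positive constant, and attach the piece of the symplectization lying between the new and old contact forms. The outcome is a Liouville structure on $U$ which agrees with the original one near $\partial U$. Extend its symplectic form by $\omega_X$ over the rest of $X$. This gives a symplectic form $\omega$, for which $X$ contains a Lagrangian submanifold diffeomorphic to $\Sigma$.

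The group $H^k(U,\partial U)$ vanishes unless $k = n$ or $2n$. Hence $[\omega] = [\omega_X]$, and the Chern classes agree except possibly in those two degrees. The top Chern class is the Euler class in both cases. The difference between the middle Chern classes is a multiple of the Poincar{\'e} dual of the vanishing cycle, which has self-intersection $\pm 2$. On the other hand, both Chern classes restrict to zero on $U$, because homotopy spheres are stably parallelizable. So that difference vanishes as well.

Suppose that $\omega$ is not exotic. Since $H^2(X;\bR)$ is one-dimensional, any path of symplectic forms on $X$ can be rescaled to have constant cohomology class. By Moser's theorem, $(X,\omega)$ is then symplectomorphic to $(X,c\,\omega_X)$ for some $c \neq 0$. This yields a Lagrangian embedding of $\Sigma$ into $(X,\omega_X)$, which contradicts Theorem \ref{th:rigid}.
\end{proof}

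\begin{remark}
The proof of Theorem \ref{th:rigid} uses the equation of $X$. It distinguishes each of our forms from $\omega_X$, but does not show that the forms associated to different $\Sigma$ are inequivalent to each other. We have also not determined whether $\omega$ and $\omega_X$ are homotopic through nondegenerate two-forms.
\end{remark}

\end{document}
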